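\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}\newcommand{\F}{\mathbb F}
\newcommand{\Ring}{\mathcal R}\newcommand{\Sym}{\mathcal S}\newcommand{\act}{\mathcal A}
\newcommand{\A}{\mathfrak A}\newcommand{\B}{\mathfrak B}
\newcommand{\ep}{\epsilon}\newcommand{\wh}{\widehat}
\DeclareMathOperator{\CZ}{CZ}\DeclareMathOperator{\Mod}{Mod}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{subsection}

\title{The algebraic Giroux criterion and its failure to detect tightness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Avdek expressed the action-filtered contact homology of a neighborhood of a convex hypersurface $W$ as a derived tensor product of two augmentations. We evaluate this product over every field of characteristic zero. It vanishes unless the augmentations are DG-homotopic, and then it is the free graded-commutative algebra on shifted linearized contact homology. We then show that this criterion characterizes tightness only when $\dim W=2$: in each higher dimension there is a convex hypersurface whose neighborhood is tight and has vanishing fully twisted contact homology. This yields closed, tight, algebraically overtwisted contact manifolds in all odd dimensions $\geq 5$.
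\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A closed convex hypersurface $W$ of dimension $2n$ is made of two Liouville fillings $V^\pm$ of a contact manifold $\Gamma$, its dividing set. It has an invariant contact neighborhood $\R_\tau\times W$. For $n=1$, Giroux's criterion \cite{Gi} decides when this neighborhood is tight. In any dimension, overtwistedness \cite{BEM} forces the contact homology $CH(\R\times W)$ to vanish \cite{BvK,CMP}. Avdek \cite{Av} described $CH(\R\times W)$ in terms of the two fillings, and showed that for $n=1$ it vanishes exactly when the neighborhood is overtwisted.

We answer two questions which this leaves open. What is the algebra $CH(\R\times W)$ in general? Does it detect tightness when $n>1$?

\subsection{Setup for main results}

Let $\F$ be a field of characteristic zero. As in \cite{Av}, the coefficient ring $\Ring$ is $\F$, or $\F[H_2(W)]$, or the Laurent ring recording Chern numbers. A contact form $\check\alpha$ on $\Gamma$, non-degenerate up to an action bound $\check L<\infty$, gives a chain-level contact homology algebra $\A=(\Sym(U),\partial)$ \cite{BH,Pa}. Here $U$ is spanned by the good Reeb orbits of action at most $\check L$, and $\Sym$ denotes the free graded-commutative algebra. The fillings give augmentations $\ep^\pm:\A\to\Ring$.

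A \emph{$CH$-admissible sequence} $(\check\alpha_i,\check L_i)$ consists of decreasing contact forms, with a nowhere zero limit, and bounds $\check L_i\to\infty$. The colimit of the corresponding $H\A_i$ is $CH(\Gamma)$. The maps $H\ep^\pm:CH(\Gamma)\to\Ring$ do not depend on auxiliary choices.

Write $\B(\ep^+,\ep^-)$ for the homotopy colimit of $\Ring\xleftarrow{\ep^+}\A\xrightarrow{\ep^-}\Ring$, recalled in \S\ref{Sec:Cyl}. Its homology is the derived tensor product of the two augmentations. We use the following result as stated.

\begin{thm}[{\cite[\S1.2]{Av}}]\label{Thm:Avdek}
For each $(\check\alpha,\check L)$ there are a contact form $\alpha$ on $\R\times W$, an action bound $L$, and auxiliary data for which the chain-level algebra $\A(\alpha,L)$ is quasi-isomorphic to $\B(\ep^+,\ep^-)$. A $CH$-admissible sequence for $\Gamma$ gives in this way, after passing to a subsequence, a $CH$-admissible sequence for $\R\times W$.
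\end{thm}

From this Avdek deduces two vanishing criteria. For $\Ring=\C$ with $\Z/2\Z$ grading, $H\A(\alpha,L)\neq0$ iff the $\ep^\pm$ are DG-homotopic. Over any $\F$, if the differentials count only planes and cylinders, $CH(\R\times W)\ne0$ iff $H\ep^+=H\ep^-$. No general formula for the algebra is given there.

\subsection{Statement of our main results}

Given an augmentation $\ep$, replace each generator $v$ by $v-\ep(v)$ and let $\partial_1$ be the linear part of $\partial$. The \emph{linearized homology} is $H^\ep=H(U,\partial_1)$. We write $[1]$ for raising degrees by one.

\begin{thm}\label{Thm:Compute}
Let $\Ring=\F$. Use the $\Z/2\Z$ grading, or any refinement of it which is respected by $\partial$ and the $\ep^\pm$. As graded algebras,
\[
H\A(\alpha,L)\cong\begin{cases}\Sym(H^{\ep^+}[1])&\text{if $\ep^+$ and $\ep^-$ are DG-homotopic over $\F$,}\\ 0&\text{otherwise.}\end{cases}
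\]
For any $CH$-admissible sequence for $\Gamma$, we have $CH(\R\times W)\neq0$ iff $\ep_i^+$ and $\ep_i^-$ are DG-homotopic for every $i$.
\end{thm}

The full analogue of Giroux's criterion would say that $\R\times W$ is tight iff its contact homology is non-zero for some choice of coefficients. This is false for every $n>1$.

\begin{thm}\label{Thm:Counter}
For each $n\geq2$ there is a closed convex hypersurface $W$ of dimension $2n$ such that $\R\times W$ is tight and
\[
CH(\R\times W;\F[H_2(W)])=0.
\]
Hence its contact homology vanishes for every choice of $\Ring$.
\end{thm}

Closed contact manifolds with vanishing contact homology are called \emph{algebraically overtwisted} \cite{BN}. Tight examples were found in dimension three by Avdek \cite{Av3}, with further three-dimensional families in \cite{LZ,ALZ}. We know of no earlier ones in higher dimensions.

\begin{cor}\label{Cor:Closed}
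For $W$ as in Theorem \ref{Thm:Counter}, the closed contact manifold $S^1\times W$ is tight and $CH(S^1\times W;\Q)=0$. So tight, algebraically overtwisted manifolds exist in every odd dimension $\geq5$.
\end{cor}

Two things are not settled here. We identify the algebra structure in Theorem \ref{Thm:Compute} only below a finite action bound. Also, our tightness proof needs an infinite cover, so it says nothing about simply connected hypersurfaces.

\subsection{Proof strategies and earlier work}

For $\ep^+=\ep^-$, Theorem \ref{Thm:Compute} is a version of the classical computation of the rational cohomology of a based loop space \cite{FHT}. We reduce to this case by moving $\ep^-$ towards $\ep^+$ one generator at a time. Each obstruction turns out to be linear. This replaces the Nullstellensatz argument, due to Dimitroglou Rizell, used in \cite{Av,ALZ}. A statement of this shape appeared in the first version of \cite{Av}. Errors were found in that version, and the corrected article proves the results described above instead.

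For Theorem \ref{Thm:Counter} with $n=2$, the $V^\pm$ are Lefschetz fibrations over an annulus, given by the two sides of a lantern relation. One contains a rigid holomorphic plane and the other does not, which kills contact homology. After unwrapping the annulus, Hurwitz moves let us complete any compact parts of the two fibrations to \emph{the same} fibration. So every compact subset of the cover embeds in a fillable contact manifold. For $n>2$ we find a suitable hypersurface inside $\R\times W\times\C^{n-2}$, using a theorem of Honda and Huang.

Passing to a cover to prove tightness is a familiar device. In \cite{AZ} it is combined with a contact homology computation in the cover. Theorem \ref{Thm:Counter} has a Legendrian predecessor in Ekholm's non-loose spheres with trivial contact homology \cite{Ek}, which are also glued from two fillings.

\subsection{Outline of the article}

\S\ref{Sec:Algebra} proves Theorem \ref{Thm:Compute}. \S\ref{Sec:Tight} proves tightness for hypersurfaces built from Lefschetz fibrations over an annulus. \S\ref{Sec:Four} gives the example with $\dim W=4$, and \S\ref{Sec:High} raises its dimension.

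\section{Algebra}\label{Sec:Algebra}

Throughout this section $\A=(\Sym(U),\partial)$ is a commutative differential graded algebra (CDGA) over a ring $\Ring\supset\Q$. The module $U$ has a homogeneous basis $v_1,\dots,v_m$, and $\partial v_j$ lies in the subalgebra $\A_{<j}$ generated by the $v_i$ with $i<j$. Ordering Reeb orbits by action gives such a basis.

\subsection{The homotopy colimit}\label{Sec:Cyl}

We use the cylinder of \cite[\S2.2]{FOT} and \cite[\S2.4]{Av}. Let $\wh U=U[1]$ and let $U^r$ be a copy of $U$. Put $\A^c=\Sym(U\oplus\wh U\oplus U^r)$, with the differential extending that of $\A$ by $\partial\wh v=v^r$ and $\partial v^r=0$.

Let $\sigma$ be the degree one derivation with $\sigma v=\wh v$ and $\sigma\wh v=\sigma v^r=0$. The derivation $D=\partial\sigma+\sigma\partial$ commutes with $\partial$, is locally nilpotent, and satisfies
\[
Dv=v^r+\sigma\partial v,\qquad D\wh v=Dv^r=0.
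\]
The two ends of the cylinder are the inclusion $I^+:\A\to\A^c$ and the map $I^-=e^DI^+$.

Write $\A^c_{<j}$ for the subalgebra generated by the $v_i,\wh v_i,v_i^r$ with $i<j$. Then $I^-v_j\in v_j+v_j^r+\A^c_{<j}$. So $\A^c$ is freely generated by $I^+U$, $I^-U$ and $\wh U$.

For augmentations $\ep,\delta$, define $\B(\ep,\delta)$ to be the quotient of $\A^c$ by the relations $I^+x=\ep(x)$ and $I^-x=\delta(x)$. Its underlying algebra is $\Sym(\wh U)$. A \emph{DG-homotopy} from $\ep$ to $\delta$ is an augmentation of $\A^c$ restricting to $\ep$ and $\delta$ on the two ends. This is the same thing as an augmentation of $\B(\ep,\delta)$.

\begin{lemma}\label{Lem:Unit}
If $x\in\A$ is a cycle and $\ep(x)-\delta(x)$ is a unit of $\Ring$, then $H\B(\ep,\delta)=0$.
\end{lemma}

\begin{proof}
Each $D^{k-1}x$ is a cycle, so $D^kx=\partial\sigma D^{k-1}x$ for $k\geq1$. Thus $I^-x-I^+x$ is a boundary. Its image in $\B(\ep,\delta)$ is a unit.
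\end{proof}

\subsection{Changing an augmentation}

Now let $\Ring=\F$. A linear map $K:U\to\F$ of degree one extends to a derivation of $\A$. The derivation $[\partial,K]$ sends $v_j$ to $K\partial v_j\in\A_{<j}$, so it is locally nilpotent. Hence $g_K=\exp[\partial,K]$ is a CDGA automorphism of $\A$.

\begin{lemma}\label{Lem:Gauge}
The CDGAs $\B(\ep,\delta)$ and $\B(\ep,\delta g_K)$ are isomorphic.
\end{lemma}

\begin{proof}
Let $\mathfrak P$ be the quotient of $\A^c$ by the relations $I^+x=\ep(x)$ alone, and regard $\A$ as a subalgebra of $\mathfrak P$ via $I^-$. Then $\mathfrak P$ is freely generated by $v_1,\wh v_1,v_2,\wh v_2,\dots$. In this order, the differential of each generator involves only earlier ones.

Extend $K$ to $\mathfrak P$ by $K\wh v=0$. Again $[\partial,K]$ is locally nilpotent, and its exponential is a CDGA automorphism of $\mathfrak P$ extending $g_K$. It carries the ideal generated by the elements $x-\delta(g_Kx)$, $x\in\A$, onto the ideal generated by the elements $x-\delta(x)$.
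\end{proof}

Replacing $v$ by $v-\ep(v)$ changes neither $\sigma$ nor $D$. So we may assume $\ep(U)=0$. Then $\partial v$ has no constant term, and its linear term is $\partial_1v$.

\begin{lemma}\label{Lem:Linear}
Suppose that $\ep(U)=0$ and that $\delta(v_i)=0$ for all $i<j$. Then in $\B(\ep,\delta)$,
\[
\partial\wh v_i=\delta(v_i)-\wh{\partial_1v_i}\qquad\text{for all } i\leq j.
\]
\end{lemma}

\begin{proof}
Let $q:\A^c\to\B(\ep,\delta)$ be the quotient map. It kills $U$, so
\[
q(Dv_i)=\partial\wh v_i+\wh{\partial_1v_i}.
\]
Let $\mathcal I_i$ be the ideal generated by the $Dv_l$ with $l<i$. As $D$ kills $\wh U$ and $U^r$, it maps $\A^c_{<i}$ into $\mathcal I_i$. It also preserves $\A^c_{<i}$. For $k\geq2$ we therefore have $D^kv_i=D^{k-1}(\sigma\partial v_i)\in\mathcal I_i$. Thus
\[
I^-v_i\equiv v_i+Dv_i \pmod{\mathcal I_i}.
\]
If $q(\mathcal I_i)=0$, this gives $q(Dv_i)=\delta(v_i)$, which is the claimed formula. When $i<j$ it also gives $q(\mathcal I_{i+1})=0$. Since $\mathcal I_1=0$, the lemma follows by induction.
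\end{proof}

\subsection{Computation of the derived tensor product}

\begin{lemma}\label{Lem:Dichotomy}
Either $H\B(\ep,\delta)=0$, or $\B(\ep,\delta)$ is isomorphic to the CDGA $\Sym(\wh U)$ with differential $\wh v\mapsto-\wh{\partial_1v}$.
\end{lemma}

\begin{proof}
Assume $\ep(U)=0$. If $\delta(U)=0$, the second alternative holds by Lemma \ref{Lem:Linear}. Otherwise let $j$ be least with $c=\delta(v_j)\neq0$. Then $v_j$ has degree zero. Let $U_{<j}$ be the span of the earlier generators.

Suppose first that $\partial_1v_j=\partial_1u$ for some $u\in U_{<j}$, which we may take of degree zero. Lemma \ref{Lem:Linear} gives $\partial(\wh v_j-\wh u)=c$. So the homology vanishes.

Suppose instead that $\partial_1v_j\notin\partial_1U_{<j}$. Choose $K:U\to\F$ of degree one with
\[
K(\partial_1U_{<j})=0,\qquad K(\partial_1v_j)=-c.
\]
For $i\leq j$, the element $[\partial,K]v_i$ lies in $\A_{<j}$ and has constant term $K(\partial_1v_i)$. Hence $[\partial,K]$ maps $\A_{<j}$ into the ideal of $\A_{<j}$ generated by $U_{<j}$, and $\delta$ kills this ideal. It follows that
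\[
\delta(g_Kv_i)=\delta(v_i)+K(\partial_1v_i)=0\qquad\text{for all }i\leq j.
\]
By Lemma \ref{Lem:Gauge} we may replace $\delta$ by $\delta g_K$. This increases $j$, so the process ends after at most $m$ steps.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Compute}]
Apply Lemma \ref{Lem:Dichotomy} to $\B(\ep^+,\ep^-)$. In the first alternative this algebra has no augmentation, so the $\ep^\pm$ are not DG-homotopic. In the second, $\wh v\mapsto0$ is an augmentation, so they are. The homology is then $\Sym(H^{\ep^+}[1])$, since $\Sym$ commutes with homology in characteristic zero. Theorem \ref{Thm:Avdek} gives the first statement.

Each $H\A(\alpha_i,L_i)$ maps unitally to $CH(\R\times W)$, which is the colimit along a subsequence. So $CH(\R\times W)$ vanishes iff one of these algebras does.
\end{proof}

\section{Lefschetz fibrations over the annulus}\label{Sec:Tight}

\subsection{Matched pairs and their hypersurfaces}\label{Sec:Matched}

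The construction in this subsection is the standard one of Thurston and Gompf; compare \cite{GS,LVW}.

Let $A=(\R/\Z)_t\times[-1,1]_p$, oriented by $dp\wedge dt$. Let $F$ be a compact, connected, oriented surface with non-empty boundary. Let $N\subset F$ be a collar, with coordinates $(r,\theta)\in(-1,1]\times\R/\Z$ on each component.

We consider Lefschetz fibrations $E\to A$ with fiber $F$, homologically non-trivial vanishing cycles, and critical values in $\{|p|<1/2\}$. Each comes with a trivialization $N\times A$ near its horizontal boundary. A \emph{matched pair} consists of two such fibrations $E^\pm$, together with an identification of their restrictions over $\{|p|\geq1/2\}$ which respects these trivializations.

Fix a number $\ell_i>0$ for each component of $N$. A \emph{fiber form} is a $1$-form $\Theta$ on $E$ such that
\begin{enumerate}
\item $\Theta=\ell_ie^rd\theta$ on the $i$th component of $N\times A$,
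\item $d\Theta$ is positive on the fibers, and
\item at each critical point, $d\Theta$ tames the complex structure of a Lefschetz chart.
\end{enumerate}
Such forms exist near any one fiber, because every irreducible component of that fiber has boundary. They can be patched by partitions of unity on $A$. So they exist globally and in families, and for a matched pair we can arrange $\Theta^+=\Theta^-$ over $\{|p|\geq1/2\}$.

For a positive function $\rho(t)$, put $\lambda=\Theta+\rho(t)\,p\,dt$. Then
\begin{align*}
d\lambda^2&=d\Theta^2+2\rho\,dp\wedge dt\wedge d\Theta,\\
p\,dp\wedge\lambda\wedge d\lambda&=p\,dp\wedge\Theta\wedge d\Theta+\rho\,p^2\,dp\wedge dt\wedge d\Theta.
\end{align*}
We call $\rho$ \emph{large} if the first form is positive everywhere and the second is positive over $\{|p|\geq1/2\}$. This condition is pointwise in $t$, it persists when $\rho$ is increased, and it holds for all sufficiently big constants. For large $\rho$, the form $\lambda$ is Liouville. Its Liouville field $Z$ satisfies $p\,dp(Z)>0$ over $\{|p|\geq1/2\}$, and $Z=\partial_r+p\partial_p$ on $N\times A$.

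To round corners, let $b=b_1(r)+b_2(|p|)-1$. Here $b_1,b_2\geq0$ have positive derivative wherever they are positive. The function $b_1$ vanishes near $r=-1$, is extended by zero, and has $b_1(0)=1$. The function $b_2$ vanishes exactly on $[0,1/2]$ and has $b_2(1)>1$. Then $db(Z)\geq0$, strictly along $\{b=0\}$.

So a matched pair gives Liouville domains $V^\pm=\{b\leq0\}\subset E^\pm$ which agree near their common boundary $\Gamma$. The resulting convex hypersurface is
\[
W=\{y^2+b=0,\ y\geq0\}\cup\{y^2+b=0,\ y\leq0\},
\]
with the first half in $E^+\times\R_y$ and the second in $E^-\times\R_y$. The contact form on $\R_\tau\times W$ is $\lambda^\pm+y\,d\tau$. We take $\rho$ to be a large constant $K$.

All of this applies equally to annuli of other lengths. If $E^+=E^-$ and $\lambda^+=\lambda^-$, then $S^1\times W$ bounds the Liouville domain $\{y^2+b\leq0\}\subset E^+\times T^*S^1$.

\subsection{Tightness}

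Say that a contact manifold is \emph{fillable in a cover} if it has a covering space in which every compact subset has a neighborhood embedding, in codimension zero, into a closed Liouville fillable contact manifold.

\begin{lemma}\label{Lem:Cover}
If $(M,\ker\alpha)$ is fillable in a cover, then it is tight. So is $(M\times\C^k,\ker(\alpha+\lambda_0))$, where $\lambda_0=\frac12\sum(x_idy_i-y_idx_i)$.
\end{lemma}

\begin{proof}
An overtwisted disk is compact and simply connected. So it would lift to the cover, and then embed in a fillable manifold. Fillable manifolds are tight \cite{BEM}.

For the product, embed a compact subset $Q$ of the cover in the boundary of a Liouville domain $X$. Choose $X$ so that its contact form agrees with $\alpha$ near $Q$. Write $B_R\subset\C^k$ for the closed ball of radius $R$. Then $Q\times B_R$ embeds in the boundary of $X\times B_{R+1}$, with corners rounded. So the product is also fillable in a cover.
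\end{proof}

\begin{thm}\label{Thm:Tight}
For any matched pair, $\R\times W$ is fillable in a cover, and hence tight.
\end{thm}

\begin{proof}
Pull everything back to the strip $\R\times[-1,1]$. We must embed the part lying over $\{|t|\leq a,\ |\tau|\le a\}$, for any $a$.

\emph{Step 1: words.} Trivialize the common parts of the two fibrations over $\{p\leq-1/2\}$ and over $\{p\geq1/2\}$, extending the trivialization of $N$. We may assume that the critical values have distinct $t$-coordinates. Over a segment $\{t\}\times[-1,1]$ without critical values, the two trivializations differ by a mapping class $\mu^\pm(t)\in\Mod(F,\partial F)$.

Read $t$ in the direction for which passing a critical value multiplies $\mu^\pm$ on the right by the positive Dehn twist about its vanishing cycle. A fibration over a rectangle, trivialized along its top and bottom, is then described by an initial mapping class and a positive word in Dehn twists. Every such pair occurs. Hurwitz moves on the word are realized by moving the critical values inside the rectangle, with the fibration unchanged near the boundary.

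Over a rectangle containing $\{|t|\leq a+2\}$, let our fibrations have data $(\mu^\pm,w^\pm)$.

\emph{Step 2: a common extension.} The group $\Mod(F,\partial F)$ is generated by twists $T_c$ about homologically non-trivial curves \cite[Chapter 4]{FM}. Using $T_cT_d^{-1}=T_d^{-1}T_{T_d(c)}$, we can write
\[
(\mu^+)^{-1}\mu^-=(u^+)^{-1}u^-
\]
for positive words $u^\pm$ in such twists. Extend the fibrations at the initial end by the words $u^\pm$. They now have the same initial mapping class, and words $v^\pm=u^\pm w^\pm$.

Let $\bar v^-$ be obtained from $v^-$ by replacing each letter $T$ by $P^{-1}TP$, where $P$ is the product of $v^+$. Extend the positive fibration at the other end by $\bar v^-$, and the negative one by $v^+$. The resulting words
\[
v^+\bar v^-\qquad\text{and}\qquad v^-v^+
\]
are Hurwitz equivalent. In particular, the extended fibrations agree near the whole boundary of the enlarged rectangle.

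Glue the two ends of the rectangle, in the same way for both signs. We obtain a matched pair $E_*^\pm$ over a longer annulus. The Hurwitz moves give a deformation from $E^-_*$ to $E^+_*$ which is constant over $\{|p|\geq1/2\}$ and near the horizontal boundary.

\emph{Step 3: contact forms.} Choose matching fiber forms on $E_*^\pm$ which equal the original ones over $\{|t|\leq a+1\}$. Join them by fiber forms along the deformation, constant over $\{|p|\geq1/2\}$. Choose a constant $K'\geq K$ which is large for this whole family. Take $\rho\geq K$ with $\rho=K$ on $\{|t|\leq a\}$ and $\rho=K'$ outside $\{|t|\leq a+1\}$.

This $\rho$ is large, so it defines a convex hypersurface $W_*$. By construction, the compact set we started with embeds in $S^1\times W_*$ when the circle is long enough.

Now increase $\rho$ linearly to $K'$, and then deform $E_*^-$ to $E_*^+$. This is a path of closed contact manifolds, starting at $S^1\times W_*$ and ending at one for which the two fibrations and forms coincide. The last one is Liouville fillable. By Gray stability, so is $S^1\times W_*$.
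\end{proof}

\section{The case $\dim W=4$}\label{Sec:Four}

\subsection{A vanishing criterion}

Let $W$ be a convex hypersurface of any dimension. Fix a contact form on $\Gamma$ and compatible cylindrical almost complex structures on $\R\times\Gamma$ and on the completions $\wh V^\pm$. Let $\gamma_1,\gamma_0$ be simple Reeb orbits, and suppose that all orbits of action at most $\act(\gamma_1)$ are non-degenerate. Consider the following conditions.
\begin{enumerate}
\item[(C1)] Up to translation, $\R\times\Gamma$ contains exactly two non-trivial rational curves with a single positive end at $\gamma_1$ or $\gamma_0$. They are regular index one cylinders from $\gamma_1$ to $\gamma_0$, of opposite signs. The torus they form is null-homologous in $W$.
\item[(C2)] No plane in $\wh V^-$ is asymptotic to $\gamma_1$ or $\gamma_0$.
\item[(C3)] In $\wh V^+$ there is exactly one index zero plane asymptotic to $\gamma_1$, and it is regular. No plane of index $-1$ is asymptotic to $\gamma_0$.
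\end{enumerate}

\begin{lemma}\label{Lem:Criterion}
If (C1)--(C3) hold, then $CH(\R\times W;\F[H_2(W)])=0$.
\end{lemma}

\begin{proof}
By exactness and (C1), a building in $\wh V^\pm$ whose only end is $\gamma_1$ is either a plane, or a cylinder followed by a plane asymptotic to $\gamma_0$. So the compactified moduli spaces which define $\partial\gamma_1$ and $\ep^\pm(\gamma_1)$ consist of the listed regular curves. They are therefore unaffected by a small perturbation making the contact form non-degenerate, and their virtual counts are their signed counts \cite[\S1]{Pa}.

The two cylinders carry the same element of $H_2(W)$ and cancel. Thus
\[
\partial\gamma_1=0,\qquad\ep^-(\gamma_1)=0,\qquad\ep^+(\gamma_1)=\pm e^{h}
\]
for some $h\in H_2(W)$. So $H\ep^+-H\ep^-$ takes a unit value on a class in $CH(\Gamma)$. This statement is independent of auxiliary data. In any $CH$-admissible sequence the class is represented by a cycle of some $\A_i$, on which $\ep_i^+-\ep_i^-$ is a unit. Apply Lemma \ref{Lem:Unit} and Theorem \ref{Thm:Avdek}.
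\end{proof}

\subsection{The matched pair}

Let $F$ be a torus with four holes. Let $d_1,d_2,d_3$ be curves parallel to the first three boundary components. Let $d_4$ bound a disk in the torus which contains these three holes but not the fourth. The $d_i$ cobound a four-holed sphere $P$, in which we have the lantern relation
\[
T_{d_1}T_{d_2}T_{d_3}T_{d_4}=T_{x_1}T_{x_2}T_{x_3}.
\]
Each $x_i$ encloses two of the first three holes. All seven curves are homologically non-trivial in $F$.

Let $\eta$ be a non-separating curve outside the disk bounded by $d_4$. Let $c_1,c_2$ be disjoint curves, each meeting $\eta$ once, which cobound a pair of pants with the first boundary component. Then $\phi=T_{c_1}^{-1}T_{c_2}$ satisfies
\begin{equation}\label{Eq:Push}
[\phi(\eta)]-[\eta]=\pm[d_1]\in H_1(F).
\end{equation}

Let $E^+\to A$ have vanishing cycles $d_1,\dots,d_4$, and let $E^-\to A$ have vanishing cycles $x_1,x_2,x_3$. Both are trivial over $\{p\leq-1/2\}$ and on the complement of a neighborhood of $P$. Topologically, each is $F\times A$ with $2$-handles attached along its vanishing cycles. Identify them over $\{p\geq1/2\}$ by the lantern relation, and over $\{p\leq-1/2\}$ by $\phi$. Let $W$ be the hypersurface of this matched pair.

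\begin{lemma}\label{Lem:Top}
\begin{enumerate}
\item The curve $d_1$ is non-zero in $H_1(V^-)$.
\item The torus $\mathbb T\subset\Gamma$ swept out over $\{p=0\}$ by the first boundary circle is null-homologous in $W$.
\item Every class in $H_2(V^+)$ on which $c_1(TV^+)$ vanishes is represented over $\{p\leq-1/2\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) There is a homomorphism $H_1(F)\to\Z/2\Z$ sending each of $d_1,d_2,d_3$ to $1$. It kills the $x_i$, and so extends over $H_1(V^-)$.

(2) Both fibrations contain a copy of $\eta\times A$. These copies agree over $\{p\geq1/2\}$ and differ by $\phi$ over $\{p\leq-1/2\}$. So $([\phi(\eta)]-[\eta])\times[S^1]$ bounds in $W$. By \eqref{Eq:Push} this class is $\pm[\mathbb T]$.

(3) The relations among the $[d_i]\in H_1(F)$ are generated by $\partial P$. Hence $H_2(V^+)=H_2(F\times A)\oplus\Z S$, where $S$ is $P$ capped off by the four thimbles. The first summand is represented over $\{p\leq-1/2\}$, and the Chern class vanishes on it. On $S$ the Chern class is the total rotation number of $\partial P$, which is $\pm\chi(P)\neq0$.
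\end{proof}

\subsection{Reeb orbits and holomorphic curves}

\begin{lemma}\label{Lem:Curves}
For any $\delta\in(0,1)$ there are data satisfying (C1)--(C3) for $W$, such that $\gamma_0,\gamma_1$ are the only orbits of action less than $2$ and
\[
1<\act(\gamma_0)<\act(\gamma_1)<1+\delta.
\]
\end{lemma}

\begin{proof}
\emph{Step 1: the contact form.} Take $\ell_1=1$ and $\ell_i=3$ for $i>1$. Let $K$ be a large multiple of $4$. Place the critical value of $E^+$ with vanishing cycle $d_1$ at $(t,p)=(0,0)$.

Over $\{|p|\leq1/2\}$, the hypersurface $\Gamma$ is $\{r=0\}$, with contact form $\ell_id\theta+Kp\,dt$. Push the first component slightly along the Liouville flow, so that the form there becomes
\[
\alpha=h\,d\theta+Kp\,dt,\qquad h=1+\varepsilon(1-16p^2)+\varepsilon^2\chi(p)\cos2\pi t.
\]
Here $\varepsilon>0$ is small, and $\chi$ is an even cutoff function equal to $1$ near $0$ and supported in $\{|p|<1/4\}$. Continue $h$ as a strictly decreasing function of $|p|$ until it joins the rounded corner.

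The only critical points of $h$ are a maximum at $(0,0)$ and a saddle at $(1/2,0)$. Let $\gamma_1$ and $\gamma_0$ be the $\theta$-circles over them. They are non-degenerate Reeb orbits. In the trivialization given by $TA$ they have $\CZ(\gamma_j)=j$.

The other orbits of this component over $\{|p|\leq1/2\}$ are multiple covers of these, or are long because $h$ is $C^2$-close to $1$. Orbits in the other components have action at least $3$. All remaining orbits wind around $A$ in the region $\{|p|\geq1/2\}$. They have action at least $K/2-C$, with $C$ independent of $K$. This proves the claims about actions.

Let $Q\subset\Gamma$ be the part of the first component over $\{|p|\leq1/4\}$. Near $Q$, take $J$ on $\ker\alpha$ to be the lift of the standard complex structure of $A$.

\emph{Step 2: (C2) and (C1).} Both orbits are homologous to $d_1$. By Lemma \ref{Lem:Top}(1) they bound no plane in $\wh V^-$ or in $\R\times\Gamma$. This proves (C2). By action, it also shows that any curve as in (C1) is a cylinder $u$ from $\gamma_1$ to $\gamma_0$.

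On the two tori $\partial Q$, the form $\alpha=d\theta\pm\frac K4dt$ is closed and has integer periods. So the $d\alpha$-area of the part of $u$ outside $\R\times Q$ is an integer. (Apply Stokes' theorem to nearby tori transverse to $u$, and pass to the limit.) This area is non-negative and less than $\delta$, so it is zero. Since $u$ is non-trivial, it lies in $\R\times Q$.

Therefore $u$ has index $1$, genus zero and one even puncture, and its normal Chern number is zero. It is then immersed \cite{HWZ} and automatically regular \cite[Theorem 1]{We}. In particular it is isolated modulo $\R$-translation. Rotation in $\theta$ preserves $J$ on $\R\times Q$, so it acts on $u$ by $\R$-translations. As the circle is compact, these translations are trivial.

A $\theta$-invariant cylinder is tangent to $\partial_\theta$ and $J\partial_\theta$, and $J\partial_\theta$ projects to a non-zero multiple of $\nabla h$. So these cylinders correspond bijectively, modulo translation, to the gradient lines joining the two critical points. There are two such lines, both in $\{p=0\}$. Their cylinders form the torus $\mathbb T$ of Lemma \ref{Lem:Top}(2).

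The signs are opposite, as in the Morse complex of $h$; compare \cite{Bo}. To see this directly, note that $(t,p)\mapsto(-t,-p)$ preserves $\alpha$ and $J$ on $Q$ and exchanges the cylinders. It fixes each $\gamma_j$ and acts by $-1$ on its normal plane. The orientation line of $\gamma_j$ is the determinant line of a capping operator, whose normal part has index $1+j$. So the involution preserves the orientation line of $\gamma_1$ and reverses that of $\gamma_0$.

\emph{Step 3: (C3).} The singular fiber of $E^+$ over $(0,0)$ has a disk component meeting the first boundary component. Since $Z=\partial_r$ along its collar, this disk completes to an embedded symplectic plane $\Delta\subset\wh V^+$ which is cylindrical over $\gamma_1$ at infinity. Choose $J$ on $\wh V^+$ so that $\Delta$ is holomorphic.

Let $\bullet$ denote intersection numbers computed by pushing ends off in the direction $\partial_p$. The plane $\Delta$ is disjoint from nearby fibers and meets the rest of its own fiber once. So $\Delta\bullet\Delta=-1$. Its relative Chern number is $\chi(\Delta)+\Delta\bullet\Delta=0$, and its index is $-1+\CZ(\gamma_1)=0$. It is regular by \cite[Theorem 1]{We}.

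Any relative class of index zero with boundary $\gamma_1$ differs from $[\Delta]$ by a class with zero Chern number. By Lemma \ref{Lem:Top}(3), the difference is represented away from $\Delta$. So every such class has intersection number $-1$ with $\Delta$.

Suppose that $u\neq\Delta$ is an index zero plane asymptotic to $\gamma_1$. The algebraic count of its intersections with $\Delta$ is $u\bullet\Delta$ plus the relative asymptotic winding number of the two ends. The latter is at most $\lfloor\CZ(\gamma_1)/2\rfloor=0$ \cite{Si}. So the count is negative, contradicting positivity of intersections.

Finally, suppose that $v$ is a plane of index $-1$ asymptotic to $\gamma_0$. Concatenating it with one of the cylinders of Step 2 gives a class of index zero. That cylinder lies in $\{p=0\}$, so it contributes nothing to the intersection number with $\Delta$. Hence $v\bullet\Delta=-1$, which is again impossible.
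\end{proof}

Theorem \ref{Thm:Tight} and Lemmas \ref{Lem:Criterion} and \ref{Lem:Curves} prove Theorem \ref{Thm:Counter} for $n=2$.

\section{Higher dimensions}\label{Sec:High}

Let $W$, $V^\pm$ and $(\Gamma,\alpha)$ be as in \S\ref{Sec:Four}, and let $k=n-2\geq1$. We write $w$ for the coordinate on $\C^k$.

\subsection{A hypersurface containing $W\times B_7$}

We use the following model of $\R\times W$; the choice of model is immaterial \cite[\S9.4]{Av}. Identify the positive and negative regions with $\wh V^\pm$. Let $s$ be the Liouville coordinate, so that $\lambda^\pm=e^s\alpha$.

Choose $\kappa(s)$ with $0\leq\kappa'\leq1$, with $\kappa=s$ for $s\geq0$, and with $\kappa=-1/2$ for $s\leq-1$. Extend it as a constant over the rest of $V^\pm$. Put $f=\pm e^{-\kappa}$ on $\wh V^\pm$, and
\[
\alpha_W=f\,d\tau+|f|\lambda^\pm.
\]
The region $\{|f|\leq1\}$ of $W$ is $[-1,1]_f\times\Gamma$, and there $\alpha_W=f\,d\tau+\alpha$.

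Give $M=\R\times W\times\C^k$ the contact form $\alpha_M=\alpha_W+\lambda_0$. It is tight by Theorem \ref{Thm:Tight} and Lemma \ref{Lem:Cover}.

\begin{lemma}\label{Lem:Stab}
There is a closed convex hypersurface $W'\supset W\times B_7$ of dimension $2n$ such that $\R\times W'$ is tight, and has an invariant contact form restricting to $\alpha_M$ on $\R\times W\times B_7$.
\end{lemma}

\begin{proof}
Where $\pm f>0$ we have
\begin{equation}\label{Eq:Product}
\alpha_M/|f|=\pm d\tau+\lambda^\pm+e^\kappa\lambda_0.
\end{equation}
Let $Z$ be the Liouville field of $\lambda^\pm+e^\kappa\lambda_0$. It is the sum of the Liouville field of $\lambda^\pm$ and $(1-\kappa')$ times that of $\lambda_0$. Hence
\[
Zf=-\kappa'f,\qquad Z|w|^2=(1-\kappa')|w|^2.
\]
On $\{|f|\leq1\}$ it equals $-f\partial_f$, so it extends smoothly across $\{f=0\}$. By \eqref{Eq:Product}, $\tau\partial_\tau+Z$ is a contact vector field on $M$, with Hamiltonian $\tau f$.

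Honda and Huang proved that any closed cooriented hypersurface in a contact manifold becomes convex after a $C^0$-small isotopy \cite{HH,EP}. Apply this to $\Gamma\times\partial B_8$ in $(\Gamma\times\C^k,\alpha+\lambda_0)$. We obtain a compact domain $\Omega$, with
\[
\Gamma\times B_7\subset\operatorname{int}\Omega\subset\Gamma\times B_9,
\]
and a contact vector field $Y$ pointing out of $\Omega$. Cut off its Hamiltonian $H$ so that it is compactly supported away from $\Gamma\times B_7$.

Write $\Omega=\{\psi\leq0\}$, where $0$ is a regular value of $\psi$ and $\psi=|w|^2$ for $|w|\geq10$. Choose $C>4\max_{\Gamma\times B_{10}}\psi$. Define a compact set $\Xi\subset W\times\C^k$ by
\[
\psi\leq Cf^2\ \text{ where }|f|\leq1,\qquad |w|^2\leq Cf^2\ \text{ where }|f|\geq1/2.
\]
The two definitions agree on the overlap, and $W\times B_7$ lies in the interior of $\Xi$. In the two regions respectively,
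\[
Z(\psi-Cf^2)=2Cf^2,\qquad Z(|w|^2-Cf^2)=(1-\kappa')|w|^2+2\kappa'Cf^2.
\]
So $Z$ points strictly out of $\Xi$, except along $\partial\Xi\cap\{f=0\}=\partial\Omega$, where it vanishes.

Let $\widetilde Y$ be the contact vector field on $M$ with Hamiltonian $\zeta(f)H$, where $\zeta$ is a cutoff function equal to $1$ near $0$ and supported in $(-1,1)$. Along $\{f=0\}$ it equals $Y$. By compactness, for small $\varepsilon>0$ the contact vector field
\[
X=\tau\partial_\tau+Z+\varepsilon\widetilde Y
\]
points strictly out of every face of $[-1,1]_\tau\times\Xi$. Round the corners and let $W'$ be the boundary. It is transverse to $X$ and contains $\{1\}\times W\times B_7$.

Cut off the Hamiltonian of $X$ away from $W'$ to make $X$ complete. Each flow line crosses $W'$ at most once, since $W'$ bounds a domain out of which $X$ points. So the flow embeds $\R\times W'$ in $M$, and $\R\times W'$ is tight. An invariant contact form on it is $\alpha_M(X)\,d\tau+\alpha_M|_{W'}$. On $\{1\}\times W\times B_7$ we have $\alpha_M(X)=f$, which gives the last claim.
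\end{proof}

\subsection{Confinement of holomorphic curves}

Let $\Gamma'$ be the dividing set of $W'$, and let $\wh V'^\pm$ be its regions. By Lemma \ref{Lem:Stab}, $\Gamma'$ contains $(\Gamma\times B_7,\alpha+\lambda_0)$, and $\wh V'^\pm$ contains $(\wh V^\pm\times B_7,\lambda^\pm+e^\kappa\lambda_0)$. We will place our orbits at a minimum in the $\C^k$ direction. This idea, and the normal index computation below, follow the treatment of $\C\times\Gamma$ in \cite{Av}.

\begin{lemma}\label{Lem:Confine}
There are data for $W'$ satisfying (C1)--(C3).
\end{lemma}

\begin{proof}
\emph{Step 1: the contact form.} Fix a function $g(|w|^2)$ which is $C^2$-close to $1$. We require that $g(0)=1$, that $g'>0$ on $[0,1)$, and that $g$ is a constant $g_0$ on $[1,\infty)$. Before constructing $W'$, apply Lemma \ref{Lem:Curves} with $\delta=g_0-1$.

Choose a contact form $\alpha'$ on $\Gamma'$ which equals $g\cdot(\alpha+\lambda_0)$ on $\Gamma\times B_6$ and is at least $\alpha+\lambda_0$ on $\Gamma\times B_7$. Make it so large elsewhere that the Liouville domains $V'^\pm$ which it defines contain $V^\pm\times B_6$. This is possible because $V^\pm\times B_6$ is compact, and backward Liouville trajectories from $\Gamma\times B_7$ stay in $\wh V^\pm\times B_7$. Take $\alpha'$ generic outside $\Gamma\times B_6$.

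Let $R$ be the Reeb field of $\alpha$, let $G=1/g$, and let $\partial_\vartheta$ generate the diagonal rotation of $\C^k$. On $\Gamma\times B_6$ the Reeb field of $\alpha'$ is
\[
(G-|w|^2G')R+2G'\partial_\vartheta.
\]
Closed orbits with $0<|w|<1$ are long, since $G'$ is small and non-zero there. Those with $|w|\geq1$ have action greater than $g_0$. So the only orbits in $\Gamma\times B_6$ of action at most $\act(\gamma_1)$ are $\gamma_j\times\{0\}$. In each coordinate direction of $\C^k$, their linearized flow is a small negative rotation, with Conley--Zehnder index $-1$.

\emph{Step 2: almost complex structures.} Let $\mathcal X$ be one of $\R\times\Gamma$ and $\wh V^\pm$, and let $\mathcal X'\supset\mathcal X\times B_6$ be its counterpart for $W'$. Choose a compatible cylindrical $J'$ on $\mathcal X'$ as follows.
\begin{enumerate}
\item[(a)] Over $\Gamma\times B_6$ we have $\ker\alpha'=\ker\alpha\oplus\{v-\lambda_0(v)R: v\in T\C^k\}$. On the cylindrical part, $J'=J\oplus i$ in this splitting.
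\item[(b)] On $\mathcal X\times B_6$, $J'$ is invariant under the torus acting on $\C^k$, and it restricts to $J$ on $\mathcal X\times\{0\}$.
\item[(c)] On the shell $\{1\leq|w|\leq6\}$, $J'$ preserves the fibers $\mathcal X\times\{w\}$, and is the lift of $i$ on their symplectic complements.
\end{enumerate}
On the cylindrical part, (b) and (c) follow from (a). They extend over the rest by averaging metrics.

On the shell, $w$ is holomorphic. The symplectic form on the complements of the fibers is $e^\kappa d\lambda_0$, and $e^\kappa>1/2$. So on complex lines in the shell, the symplectic form of $V'^\pm$ and the form $d\alpha'$ on the cylindrical part are both at least $\frac12w^*d\lambda_0$.

\emph{Step 3: curves stay near $w=0$.} Let $u$ be a connected rational curve in $\mathcal X'$ with a single positive end, at some $\gamma_j\times\{0\}$. Define its energy by integrating the symplectic form over the part in $V'^\pm$, if any, and $d\alpha'$ over the cylindrical part. By Stokes' theorem, the energy is less than $2$.

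Suppose that $u$ passes through a point with $w=w_0$, where $|w_0|=7/2$. The ball of radius $2$ about $w_0$ lies in the shell. By Step 1, no puncture of $u$ is asymptotic to an orbit in the shell. So $w\circ u$ is a proper holomorphic map over this ball.

It is non-constant on the component through the given point. Otherwise that component would be open and closed in the domain, although $u$ has an end at $w=0$. By monotonicity in $\C^k$, its area is at least $4\pi$. The energy of $u$ is then at least $2\pi$, a contradiction. Thus $u$ lies in $\mathcal X\times B_{7/2}$, and all its ends lie over $w=0$.

\emph{Step 4: curves lie in $w=0$.} Each hypersurface $\{w_i=0\}$ is the fixed set of a circle action preserving $J'$, so it is holomorphic. Suppose that $w_i\circ u$ is not identically zero. Then its zeros count positively.

Near each puncture, $w_i\circ u$ solves a linear Cauchy--Riemann equation whose asymptotic operator has index $-1$. So its winding number is at most $-1$ at the positive end, and at least $0$ at each negative end \cite{HWZ}. The number of zeros is the first winding number minus the sum of the others. This is negative, which is impossible. Hence $u$ lies in $\mathcal X\times\{0\}$.

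\emph{Step 5: regularity and signs.} By torus invariance, the linearized operator at $u$ is the direct sum of the operator in $\mathcal X$ and $k$ complex linear operators on trivial line bundles. If $u$ has $m$ negative ends, each of the latter has index
\[
(1-m)+(-1)-m(-1)=0.
\]
The winding argument of Step 4 shows that each is injective, and so invertible. Thus $u$ has the same index in $\mathcal X$ as in $\mathcal X'$, and is regular in one iff it is regular in the other. Complex linear isomorphisms do not affect orientations, so the two cylinders still have opposite signs.

Their torus is null-homologous in $W\times\{0\}\subset W'$. So (C1)--(C3) pass from $W$ to $W'$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{Thm:Counter}]
The case $n=2$ was proved in \S\ref{Sec:Four}. For $n>2$, the neighborhood $\R\times W'$ is tight by Lemma \ref{Lem:Stab}. Its fully twisted contact homology vanishes by Lemmas \ref{Lem:Confine} and \ref{Lem:Criterion}. Exactness of the unit persists under specialization of coefficients.
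\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:Closed}]
The manifold $S^1\times W$ is covered by the tight manifold $\R\times W$, so it is tight. It is obtained from $[-1,1]\times W$ by gluing the two convex boundary components. By the convex gluing theorem \cite[Theorem 1.10]{CGHH}, such a gluing induces a homomorphism of unital $\Q$-algebras
\[
CH(\R\times W;\Q)\to CH(S^1\times W;\Q).
\]
The source is zero, and therefore so is the target.
\end{proof}

\end{document}
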